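# The generic Torelli theorem for Horikawa surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general minimal surface of general type with $K^2=1$ and $p_g=2$ is determined by the rational Hodge structure on its second cohomology. The same holds on every irreducible component of the moduli space of regular minimal surfaces of general type with $5K^2\le 11p_g-23$. This sector contains the whole Noether line. The proof reconstructs a genus two pencil from the variation of Hodge structure. For $K^2=1$, where first-order data are known to be insufficient, it uses the second derivative of the period map.

## 1. Introduction

We work over $\mathbb C$. Let $\mathfrak M(K^2,p_g)$ be the moduli space of minimal surfaces of general type with $q=0$ and the given invariants. Horikawa [Ho] classified those with $K^2=2p_g-4$ (the Noether line) and those with $K^2=2p_g-3$. The smallest are the *I-surfaces*, with $K^2=1$ and $p_g=2$. Their canonical models are hypersurfaces of degree 10 in $\mathbb P(1,1,2,5)$, and their moduli space is irreducible of dimension 28.

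**Previous results.** For I-surfaces, Usui [Us] proved the infinitesimal Torelli theorem. Hayashi [Ha] showed that the infinitesimal variation of Hodge structure does not determine the surface, so the usual route to generic Torelli is closed. Pearlstein and Zhang [PZ] proved generic Torelli for the 16-dimensional subfamily of bidouble planes, for the period map that remembers the $(\mathbb Z/2)^2$-action. Friedman and Griffiths [FG] proved a Torelli theorem for one boundary stratum of singular I-surfaces. On the Noether line, an approach by degeneration is proposed in [AEHK].

Generic Torelli is known for most projective hypersurfaces [Do, Vo], for certain weighted hypersurfaces [Sa], and for many Jacobian elliptic surfaces [Ch, SB]. It fails for $K^2=p_g=1$ [Ca].

**Theorem A.** *Assume that*
$$(K^2,p_g)=(1,2)\qquad\text{or}\qquad 5K^2\le 11p_g-23 .$$
*Let $S$ be a very general point of any irreducible component of $\mathfrak M(K^2,p_g)$. Let $S'$ be any minimal surface of general type with $q=0$; if $K^2=8$, assume that $S'$ lies on the same component as $S$. If $H^2(S,\mathbb Q)\cong H^2(S',\mathbb Q)$ as Hodge structures, then $S\cong S'$.*

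The isomorphism need not preserve the lattice or the polarization. In particular, the period map of each component has degree one onto its image.

The theorem covers the full moduli space of I-surfaces and every component on the Noether line. More generally, it covers every regular component with $K^2=2p_g-4+k$ and $p_g\ge5k+3$. Two of these components consist generically of double planes, and Donagi's method applies to them. To my knowledge the other cases are new. The theorem concerns very general $S$, and does not assert that the period map is injective everywhere.

The proof also applies to components outside the sector.

**Theorem B.** *Let $\mathfrak M$ be an irreducible component of $\mathfrak M(2p_g-4+k,\,p_g)$, with $p_g\geq5$. Suppose that its general member has a genus two fibration $f$ over $\mathbb P^1$ such that both summands of $f_*\omega_f$ have degree at least $\max(3,k+2)$. Then a very general $S\in\mathfrak M$ is determined among all members of $\mathfrak M$ by the Hodge structure $H^2(S,\mathbb Q)$.*

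**Method.** A general pencil is a rational curve in the threefold $\overline{\mathcal M}_2$, and its deformations are the sections of its normal bundle. The Siegel space gives $\mathcal M_2$ a conformal structure, and the derivative of the period map is concentrated at the points where the curve has a null tangent (§3). From this we recover the normal bundle (§§4–5). A local isomorphism of variations of Hodge structure then comes from a local conformal map of the Siegel space. Liouville's theorem and the vanishing cycles force this map to lie in $\mathrm{Sp}_4(\mathbb Z)$ (§6).

The null points play the role of the ramification points of the classifying map in Shepherd-Barron's work on elliptic surfaces [SB]. The passage from a map between families of rational curves to a map of the ambient space is in the spirit of Hwang and Mok [HM].

## 2. Genus two pencils

For a coherent sheaf $\mathcal V$ on $\mathbb P^1$, write $\mathcal V\ge r$ if every summand of $\mathcal V/\text{torsion}$ has degree at least $r$. This property passes to the target of a generically surjective map.

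### 2.1. Equations

A *pencil* is a relatively minimal genus two fibration $f:S\to\mathbb P^1$ with $q(S)=0$. Write
$$\mathcal E=f_*\omega_f=\mathcal O(a)\oplus\mathcal O(b),\qquad a\ge b\ge1,\qquad e=a+b,$$
and let $x_0,x_1$ be local generators of $\mathcal O(a),\mathcal O(b)$.

We use the following structure theory [CP, §4]. There is an effective divisor $\Theta$ on $\mathbb P^1$, of degree $k$, such that
$$p_g=e-2,\qquad K_S^2=2p_g-4+k .$$
The relative canonical algebra is locally
$$\mathcal O[x_0,x_1,y,z]/(Q,\;z^2-W),\qquad Q=Q_0(x_0,x_1)-\epsilon y .$$
The variables have weights $1,1,2,3$, the forms $Q$ and $W(x_0,x_1,y)$ have degrees 2 and 6, and $\epsilon$ is an equation of $\Theta$. Globally the algebra is $\mathcal A\oplus(\mathcal A\otimes\mathcal Z)$. Here $\mathcal A$ is generated by $x_0,x_1,y$, the line bundle $\mathcal Z=(\det\mathcal E)(\Theta)$ is generated by $z$, and $W$ is a map $\mathcal Z^2\to\mathcal A_6$.

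We have $\mathrm{Sym}^6\mathcal E\subset\mathcal A_6\subset(\mathrm{Sym}^6\mathcal E)(3\Theta)$. So the smooth fibres are given by $z^2=F$, where $F$ is a section of $(\mathrm{Sym}^6\mathcal E)(k-2e)$. Since $x_0^2$ does not divide $F$, we get $3b-a+k\ge0$. This is Xiao's inequality [X1]
$$4b\ge e-k. \tag{1}$$

We consider two types of pencil.

- **Type I:** $(a,b,k)=(3,1,0)$.
- **Type II:** $b\ge\max(3,k+2)$ and $(a,b,k)\ne(3,3,1)$.

In type I the coefficient of $x_0^ix_1^{6-i}$ in $F$ has degree $2i-2$. Hence
$$F=x_0F_5,\qquad F_5=x_1^5+a_2x_0x_1^4+\dots+a_{10}x_0^5,$$
with $a_j$ a form of degree $j$ on the base. These are the canonical pencils of I-surfaces, with the base point blown up. The exceptional curve meets each fibre in the Weierstrass point $P=\{x_0=0\}$.

Both types are preserved by small deformations. For type II this follows from semicontinuity. In type I the exceptional curve persists, and the restriction of $\omega_f$ to it is a quotient $\mathcal O(1)$ of $\mathcal E$.

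For a smooth fibre $C$, put $R=\mathbb C[x_0,x_1]/(\partial_0F,\partial_1F)$. This Gorenstein ring has Hilbert function $1,2,3,4,5,4,3,2,1$. By Griffiths' residue calculus, the cup product $H^1(T_C)\otimes H^0(\omega_C)\to H^1(\mathcal O_C)$ is the multiplication $R_6\otimes R_1\to R_7$. The partials of $F$ have no common zero, so
$$R_5=x_0R_4,\qquad R_6=x_0^2R_4. \tag{2}$$

### 2.2. Deformations

Consider all curves $\{Q=z^2-W=0\}\subset\mathbb P(1,1,2,3)$, with $Q\neq0$, that avoid the singular points of the ambient space. Their coordinate rings are their canonical rings. In a deformation of such a curve the generators and relations lift, so the deformation has the same form. These curves therefore form a smooth irreducible open substack $\mathcal G$ of the stack of curves.

Outside a subset of codimension two, the curves in $\mathcal G$ are stable with at most one node. Indeed, for $\epsilon\ne0$ they are given by binary sextics, and the general curve with $\epsilon=0$ consists of two elliptic curves meeting at a node.

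The relative canonical model of a pencil defines a map $u:\mathbb P^1\to\mathcal G$. The pullback of the tangent complex is locally a map of vector bundles in degrees $-1,0$. This map is generically injective, hence injective. Let $\mathcal T$ be its cokernel, a sheaf of rank 3. Deformations of $u$ have tangent space $H^0(\mathcal T)$ and obstructions in $H^1(\mathcal T)$. Varying $W$ gives a map
$$\mathrm{Sym}^6\mathcal E\otimes\mathcal Z^{-2}\longrightarrow\mathcal T, \tag{3}$$
which at a smooth fibre is the projection onto $R_6$.

**Lemma 2.1.** *For a pencil of type I or II, $\mathcal T\ge4$.*

*Proof.* By (2), the restriction of (3) to the sextics divisible by $x_0^2$ is generically surjective. Thus $\mathcal T\ge 2a+4b-2(e+k)=2b-2k$, which settles type II.

In type I, the relation $\partial_1F=0$ gives $x_0x_1^4\in x_0^2R_3$. Hence $R_6=x_0^3R_3$, and $\mathcal T\ge3a+3b-2e=4$. ∎

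At a smooth fibre, the cup product identifies $\mathcal T_t$ with the space of symmetric bilinear forms on $\mathcal E_t$. The determinant is a nondegenerate quadratic form on $\mathcal T_t$, defined up to scale. We call its zeros *null vectors*. Over the smooth fibres, let
$$\kappa:\mathcal E\to\mathcal E^*\otimes\Omega^1_{\mathbb P^1}$$
be the Kodaira–Spencer map. In terms of a period matrix $\tau(t)$, it is $d\tau$.

**Definition 2.2.** A pencil of type I or II is *good* if the following conditions hold.

1. The fibres of its relative canonical model are stable with at most one node, and $u$ is transverse to the boundary of $\overline{\mathcal M}_2$. In particular, this model is smooth and equals $S$.
2. $\det\kappa$ has a simple pole at each irreducible singular fibre, and neither a zero nor a pole at each reducible fibre. Its zeros $t_1,\dots,t_\nu$ are simple. We let $\eta_i\in\mathcal E_{t_i}$ span the kernel of $\kappa(t_i)$.
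3. In type I, no 1-form $\eta_i$ has a double zero, and the derivative of the period map on $H^0(\mathcal T)$ has rank 28.
4. If $(a,b,k)=(3,3,0)$, so that $S$ is a double cover of $\mathbb P^1\times\mathbb P^1$ branched in bidegree $(6,6)$, then the other projection also satisfies conditions 1 and 2.

**Proposition 2.3.** *A general small deformation of a pencil of type I or II is good.*

*Proof.* By Lemma 2.1, $u$ has a smooth versal deformation space $B$. The evaluation map $B\times\mathbb P^1\to\mathcal G$ is smooth because $H^1(\mathcal T(-1))=0$. So a general member avoids any given closed subset of codimension two and is transverse to the boundary. This gives condition 1.

Since $H^1(\mathcal T(-2))=0$, evaluation of 1-jets is also a submersion. Near an irreducible singular fibre $t=0$, the period matrix has $\tau_{11}=\frac1{2\pi i}\log t+(\text{holomorphic})$, and its other entries are holomorphic. The pole of $\det\kappa$ is simple if $\tau_{22}'(0)\neq0$. On this boundary divisor $\tau_{22}$ is the period of the normalization, which is nonconstant. Near a reducible fibre $\tau$ is holomorphic, and $\det d\tau$ restricts on the boundary divisor to $d\tau_{11}\,d\tau_{22}\neq0$. Failure of condition 2 at a singular fibre therefore has codimension at least two in the space of 1-jets.

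Over $\mathcal M_2$, the nonzero null jets form a smooth hypersurface. The zero jets, and the null jets whose kernel has a double zero, have codimension at least two. A general member avoids these loci and is transverse to the hypersurface. This gives condition 2 and the first part of condition 3.

The second part of condition 3 holds generically by the infinitesimal Torelli theorem [Us], since the pencils of type I form an irreducible family dominating $\mathfrak M(1,2)$. Condition 4 holds generically by symmetry. ∎

For a good pencil, $u$ is an immersion. Its normal bundle $\mathcal N=\mathcal T/T_{\mathbb P^1}$ has rank two, and $\mathcal N\ge4$. On $\overline{\mathcal M}_2$ we have Mumford's relations $10\lambda=\delta_0+2\delta_1$ and $K=13\lambda-2\delta$. With Noether's formula, they show that there are $k$ reducible fibres and $10e-2k$ irreducible singular fibres, and that $\deg\mathcal T=7e-2k$. Also, $\det\kappa$ is a meromorphic section of $\mathcal O(-2e-4)$. Hence
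$$\deg\mathcal N=7e-2k-2,\qquad h^0(\mathcal N)=7e-2k,\qquad \nu=8e-2k-4>\deg\mathcal N+1. \tag{4}$$

A *good family* is a map $u:M\times\mathbb P^1\to\overline{\mathcal M}_2$, with $M$ a small polydisc, such that every member is a good pencil and
$$T:=T_mM\longrightarrow H^0(\mathcal N)$$
is an isomorphism at every $m$. Every good pencil belongs to a good family, because $H^1(\mathcal T)=0$. We identify $T$ with $H^0(\mathcal N)$, and put $T(-D)=H^0(\mathcal N(-D))$. The points $t_i$ depend holomorphically on $m$.

## 3. The derivative of the period map

Fix a member $S$ of a good family. Put
$$\mathcal F=\mathcal E\otimes\Omega^1_{\mathbb P^1},\qquad H=H^0(\mathcal F)=H^{2,0}(S).$$
The symmetric forms on $\mathcal E_{t_i}$ that kill $\eta_i$ are the multiples of $\kappa(t_i)$. So $(v,\alpha)\mapsto v(\alpha,\eta_i)$ is a perfect pairing $\mathcal N_{t_i}\times\mathcal F_{t_i}\to\mathbb C$, defined up to scale. It gives a bilinear form on $T\times H$:
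$$\beta_i(h,\omega)=h(t_i)\big(\omega(t_i),\eta_i\big).$$
Let $\mathcal B\subset T^*\otimes H^*$ be the image of the transpose of the derivative $T\otimes H\to H^{1,1}(S)$ of the period map.

**Lemma 3.1.** *$\mathcal B$ is spanned by $\beta_1,\dots,\beta_\nu$. The period map of a good family is an immersion.*

*Proof.* Over the smooth fibres, the relative cotangent sequence gives an exact sequence
$$\mathcal E\xrightarrow{\ \kappa\ }\mathcal E^*\otimes\Omega^1_{\mathbb P^1}\to R^1f_*\Omega^1_S\to\mathcal O\to0 .$$
Here $\mathcal Q=\operatorname{coker}\kappa=\bigoplus_i\mathbb C_{t_i}$, the $i$-th coordinate being evaluation on $\eta_i$. The last map is integration over the fibre $C$. It is defined on all of $\mathbb P^1$, and its kernel is a torsion sheaf. The Leray map $H^1(\Omega^1_S)\to H^0(R^1f_*\Omega^1_S)$ is onto, so we get a surjection
$$\pi:[C]^\perp\to H^0(\mathcal Q),\qquad [C]^\perp\subset H^{1,1}(S).$$

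Now $h^{1,1}=10\chi(\mathcal O_S)-K_S^2=\nu+k+2$, so $\ker\pi$ has dimension $k+1$. It contains the classes of all fibre components, and hence equals their span. By Zariski's lemma and $K_SC=2$, this span meets trivially the subspace $V$ orthogonal to $K_S$ and to all fibre components. So $\pi$ is injective on $V$. The derivative of the period map takes values in $V$, since these classes stay algebraic in the family.

Over a disc around $t_i$, the Kodaira–Spencer class of $h\in T$ comes from the section $\partial_hu$ of $R^1f_*T_{S/\mathbb P^1}=\mathcal T$. Its product with $\omega$ therefore comes from the section $\partial_hu(\omega,\cdot)$ of $\mathcal E^*\otimes\Omega^1_{\mathbb P^1}$. Thus $\pi(h\cdot\omega)=(\beta_i(h,\omega))_i$, which proves the first claim.

In type I the second claim is part of Definition 2.2. In type II, $\mathcal F$ is globally generated. So a vector $h$ killed by all $\beta_i$ vanishes at every $t_i$, and $h=0$ by (4). ∎

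Call two good families over the same base $M$ *Hodge equivalent* if there is a flat isomorphism $H^2(S_m,\mathbb C)\cong H^2(S'_m,\mathbb C)$ preserving the Hodge filtrations for all $m$. They then have the same $e$, $k$, $\nu$ and type, and we may identify $H=H'$ and $\mathcal B=\mathcal B'$. Primes refer to the second family.

**Proposition 3.2.** *Let two good families be Hodge equivalent. After reparametrizing the second by automorphisms of $\mathbb P^1$ depending holomorphically on $m$, and renumbering, we have*
$$t_i=t_i'\quad\text{for all } i,\qquad T(-t)=T'(-t)\quad\text{for all } t\in\mathbb P^1,$$
*at every $m\in M$. In the case $(3,3,0)$, we may first have to replace the pencils of the second family by the other projections.*

The next two sections prove this proposition.

## 4. Pencils of type II

Here $\mathcal F\ge1$, so $\Sigma=\mathbb P(\mathcal F)$ is a smooth rational normal scroll in the projective space of lines in $H^*$. It is cut out by quadrics. A form $\beta\in\mathcal B$ of rank two defines a projective line $\Lambda_\beta$, the image of $T\to H^*$. The form $\beta_i$ has rank two. Its line is the fibre of $\Sigma$ over $t_i$, and its kernel in $T$ is $T(-t_i)$.

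The pairings of §3 define a surjection $\mathcal N\otimes\mathcal F\to\mathcal Q$. Let $\mathcal K$ be its kernel.

**Lemma 4.1.** $\mathcal K\ge5$.

*Proof.* The Koszul map $G\mapsto x_0G\otimes x_1-x_1G\otimes x_0$, followed by (3), gives a map
$$\mathrm{Sym}^5\mathcal E\otimes\det\mathcal E\otimes\mathcal Z^{-2}\to\mathcal T\otimes\mathcal E .$$
At a smooth fibre, the complex $0\to R_5\to R_6\otimes R_1\to R_7\to0$ is exact, because the socle of $R$ has degree 8 and the dimensions are $4,6,2$. So the image of our map at such a fibre is the kernel of the cup product. By (2), the quintics divisible by $x_0$ have the same image.

Twist by $\Omega^1_{\mathbb P^1}$ and project to $\mathcal N\otimes\mathcal F$. The resulting map lands in $\mathcal K$. Where $\kappa$ is invertible, the kernel of the cup product is complementary to $T_{\mathbb P^1}\otimes\mathcal E$, so the map is generically surjective. Therefore
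$$\mathcal K\ge(a+4b)+e-2(e+k)-2=3b-2k-2\ge5. \qquad∎$$

**Lemma 4.2.** *Let $\beta\in\mathcal B$ have rank two. Then $\Lambda_\beta\subset\Sigma$. If $\Lambda_\beta$ is a fibre of $\Sigma$, then $\beta$ is a multiple of some $\beta_i$.*

*Proof.* Assume that $\Lambda_\beta$ is a fibre or is not contained in $\Sigma$. It suffices to show that $\beta$ is then a multiple of some $\beta_i$.

Let $U\subset H$ be the kernel of $\beta$, of codimension two, and let $\mathcal U\subset\mathcal F$ be the subsheaf it generates. If $\Lambda_\beta$ is the fibre over $t$, then $\mathcal U=\mathcal F(-t)$. Otherwise $\mathbb P(\mathcal F/\mathcal U)=\Lambda_\beta\cap\Sigma$ has length at most two, so $\mathcal F/\mathcal U$ is a cyclic torsion sheaf of length at most two. In both cases $\mathcal U\supset\mathcal F(-D)$ for an effective divisor $D$ of degree at most two.

Let $\mathcal P$ be the kernel of $U\otimes\mathcal O\to\mathcal U$. Then $H^1(\mathcal P)=H^0(\mathcal U)/U$ has dimension at most two, so $\mathcal P\ge-3$. Hence $H^1(\mathcal N\otimes\mathcal P)=0$, and $T\otimes U\to H^0(\mathcal N\otimes\mathcal U)$ is onto.

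Write $\beta=\sum c_i\beta_i$, and regard this sum as a functional on $H^0(\mathcal N\otimes\mathcal F)$. We have shown that it kills $H^0(\mathcal N\otimes\mathcal F(-D))$. Since $H^1(\mathcal K(-D))=0$, this space maps onto $\bigoplus_{t_i\notin D}\mathcal Q_{t_i}$. So $c_i=0$ whenever $t_i\notin D$, and at most two coefficients are nonzero. If two were nonzero, $\beta$ would have rank four, because $\mathcal N\ge1$ and $\mathcal F\ge1$. ∎

*Proof of Proposition 3.2 in type II.* Apply Lemma 4.2 to the forms $\beta_j'\in\mathcal B$. It shows that $\nu$ fibres of $\Sigma'$ lie on $\Sigma$. A quadric containing $\Sigma$ thus gives a section of $\mathrm{Sym}^2\mathcal F'$ with $\nu>2e$ zeros, and this section must vanish. Hence $\Sigma'=\Sigma$.

A smooth scroll has a unique ruling unless it is a quadric, which is the case $(3,3,0)$. In that case we change the projection of the second family if necessary. The family remains good: the injective derivative of the period map factors through the new map $T\to H^0(\mathcal N')$, which is therefore an isomorphism.

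The rulings now agree, and this identifies the two base curves holomorphically in $m$. By Lemma 4.2 we may renumber so that $\beta_i'$ is a multiple of $\beta_i$. Then $t_i=t_i'$ and $T(-t_i)=T'(-t_i)$.

The kernel of the evaluation map $T\otimes\mathcal O\to\mathcal N$ is a sum of copies of $\mathcal O(-1)$. Its map to $\mathcal N'$ vanishes at the $\nu>\deg\mathcal N'+1$ points $t_i$, so it is zero. Thus $T(-t)=T'(-t)$ for every $t$. ∎

## 5. I-surfaces

In type I we have $\dim T=\nu=28$ and $\deg\mathcal N=26$. Moreover $\mathcal F=\mathcal O(1)\oplus\mathcal O(-1)$ and $H=H^0(\mathcal O(1))\,x_0$. The base curve is therefore the space of lines in $H^*$, via $t\mapsto\mathrm{ev}_t$, and
$$\beta_i=\theta_i\otimes\mathrm{ev}_{t_i},\qquad\theta_i(h)=h(t_i)(x_0,\eta_i).$$
By Lemma 3.1, the $\theta_i$ form a basis of $T^*$. The rank of $\sum c_i\beta_i$ is then the dimension of the span of the $\mathrm{ev}_{t_i}$ with $c_i\ne0$. So the elements of rank one in $\mathcal B$ are exactly the nonzero multiples of the $\beta_i$.

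Thus the variation of Hodge structure determines the base curve and the points $t_i$. It also determines each $\theta_i$ as a holomorphic 1-form on $M$, up to a nonvanishing function.

At a single point of $M$, these data amount to 28 points on a line, which have only 25 moduli. This explains the failure found in [Ha]. The missing information is carried by the subspaces
$$E_i=\{h\in T:\ \iota_h(\theta_i\wedge d\theta_i)=0\},$$
which do not depend on the scaling of $\theta_i$.

### 5.1. Moving the Weierstrass point

Move the branch point $x_0=0$ of a fibre, keeping the roots of $F_5$ fixed. This deformation is given by the sextic $x_1F_5$, and it defines a map $\mathcal L=\mathcal O(-2)\to\mathcal T$. The map is nowhere zero, because the deformation changes the cross-ratio of four simple branch points.

At a smooth fibre, $x_0\cdot x_1F_5=x_1F=0$ in $R_7$. So $\mathcal L_t$ is the null line with kernel $x_0$. It is not tangent to $u$, since $x_0$ has a double zero and no $\eta_i$ does. At a nodal fibre, $\mathcal L_t$ is tangent to the boundary, so again it is not tangent to $u$.

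Hence $\mathcal L$ is a subbundle of $\mathcal N$, and $\mathcal N/\mathcal L\cong\mathcal O(28)$. Write $\bar h$ for the image of a section $h$ in this quotient. The functional $v\mapsto v(x_0,\eta_i)$ kills $\mathcal L_{t_i}$, so up to scale
$$\theta_i(h)=\bar h(t_i).$$

**Lemma 5.1.** *We have $T(-2t_i)\subset E_i$. If $h\in E_i$, then $\bar h$ vanishes to order at least two at $t_i$.*

*Proof.* Work in the Kuranishi space of the fibre over $t_i$. Forgetting the branch point under $P$ is a submersion onto an open subset of $M_{0,5}$. Choose coordinates $(s,w,r)$ in which this submersion is $(s,w)$, and such that $s$ is a local parameter on our curve. Then $\partial_r$ spans $\mathcal L$.

The members of the family are graphs $w=w(m,s)$, $r=r(m,s)$. The normal section attached to $h$ is $(d_Mw(h),\,d_Mr(h))$, where $d_M$ denotes the differential in $m$ at fixed $s$. Its image $\bar h$ is $d_Mw(h)$.

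Let $s_i(m)$ be the $s$-coordinate of the point $t_i(m)$. Evaluating everything at $s=s_i(m)$, we have
$$\theta_i=d_Mw,\qquad d\theta_i=ds_i\wedge d_Mw_s .$$
The function $s_i$ is a simple zero of
$$s\mapsto\mathfrak q_{(s,w,r)}(\dot u,\dot u),\qquad \dot u=(1,w_s,r_s),$$
where $\mathfrak q$ is the bilinear form associated with the determinant. By implicit differentiation, $ds_i$ is a linear combination of
$$d_Mw,\quad d_Mr,\quad d_Mw_s,\quad d_Mr_s .$$
These four covectors are independent because $\mathcal N\ge1$, and their common kernel is $T(-2t_i)$.

The coefficient of $d_Mr_s$ in $ds_i$ is a nonzero multiple of $\mathfrak q(\dot u,\partial_r)$. This is nonzero, since two non-proportional null vectors of a nondegenerate ternary form are never orthogonal. Thus $\theta_i\wedge d\theta_i$ is the product of three independent covectors, and
$$E_i=\ker d_Mw\,\cap\,\ker d_Mw_s\,\cap\,\ker ds_i .$$
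Both claims follow. ∎

### 5.2. Proof of Proposition 3.2 in type I

It remains to express the subspaces $T(-t)$ in terms of the $t_i$, $\theta_i$ and $E_i$. Fix $m$, and choose a coordinate $t$ in which all $t_i$ are finite. Define an operator $L$ on $T$ by
$$\theta_i(Lh)=t_i\,\theta_i(h)\qquad(1\le i\le28),$$
and put
$$A=\{h\in T:\ (L-t_i)^2h\in E_i\text{ for all }i\}.$$
Both $L$ and $A$ are determined by the variation of Hodge structure and the coordinate. Put $T_j=T(-j\infty)$. We claim that
$$T_3=\{h\in T:\ h\in A\text{ and }Lh\in A\}. \tag{5}$$

On $T_1$, the operator $L$ is multiplication by $t$. So for $h\in T_2$ we have $(L-t_i)^2h=(t-t_i)^2h\in T(-2t_i)\subset E_i$. Hence $T_2\subset A$, and $T_3$ is contained in the right side of (5).

For the converse, regard $\bar h$ as a polynomial of degree at most 28, and put $\Pi=\prod_i(t-t_i)$. The polynomial $t\bar h-\overline{Lh}$ vanishes at all $t_i$. Therefore
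$$\overline{Lh}=t\bar h-p(h)\,\Pi,$$
where $p(h)$ is a polynomial of degree at most one. If $p(h)=0$, then $th-Lh\in H^0(\mathcal L(\infty))=0$, so $Lh=th$.

Put $p_j=p(L^jh)$. Applying the formula twice gives
$$\overline{(L-t_i)^2h}=(t-t_i)^2\,\bar h-\big((t-2t_i)p_0+p_1\big)\Pi .$$
If $h\in A$, the left side vanishes to order at least two at $t_i$, by Lemma 5.1. Since $\Pi$ has simple zeros, $p_1(t_i)=t_i\,p_0(t_i)$. This holds at all 28 points, so $p_1=tp_0$.

If also $Lh\in A$, then $p_2=tp_1=t^2p_0$. As $\deg p_2\le1$, we get $p_0=p_1=p_2=0$. Hence $t^3h=L^3h$ lies in $T$, that is, $h\in T_3$. This proves (5).

Finally, since $\mathcal N\ge4$,
$$T(-\infty)=T_1=T_3+LT_3+L^2T_3,\qquad T(-c)=(L-c)\,T_1\quad(c\in\mathbb C).$$
So all the subspaces $T(-t)$ are determined by the variation of Hodge structure. ∎

## 6. Recovering the surface

**Lemma 6.1.** *The vanishing cycles of a good pencil span $H_1(C,\mathbb Z)$, where $C$ is a smooth fibre.*

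*Proof.* We first show that $H_1(S,\mathbb Z)=0$. Otherwise $S$ has a connected étale cover of degree $n\ge2$. The fibres of $f$ are reduced, so the induced fibration has connected fibres, of genus $n+1\geq3$. Its slope $\omega_f^2/\deg f_*\omega_f$ equals that of $f$, which is $2+k/e<5/2$. This contradicts the slope inequality [X2], which gives the lower bound $4-4/(n+1)\ge8/3$.

Next, intersection with $C$ maps $H_2(S,\mathbb Z)$ onto $\mathbb Z$. Indeed, the image contains $K_SC=2$. If it were $2\mathbb Z$, unimodularity would give $[C]=2D$ with $D^2=0$ and $K_SD=1$. This contradicts $D^2\equiv K_SD\pmod2$.

The exact sequence $H_2(S)\to\mathbb Z\to H_1(S\setminus C)\to H_1(S)$ now gives $H_1(S\setminus C,\mathbb Z)=0$. But $S\setminus C$ is a Lefschetz fibration over $\mathbb C$, so this group is the first homology of a fibre modulo the vanishing cycles. ∎

**Theorem 6.2.** *If two good families over $M$ are Hodge equivalent, then $S_m\cong S'_m$ for every $m\in M$.*

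*Proof.* Normalize the families as in Proposition 3.2. Fix $m_0\in M$ and a small neighbourhood $X$ of $(m_0,t_1(m_0))$ in $M\times\mathbb P^1$. Let $\tau,\tau':X\to\mathbb H_2$ be the period maps of the fibres, with values in the Siegel space. The Torelli map is a local isomorphism in genus two, and sections of $\mathcal N$ separate 1-jets. Therefore
$$j=(\tau,[\partial_t\tau]):X\longrightarrow\mathbb P(T\mathbb H_2)$$
is a submersion to the bundle of tangent directions. The same holds for $j'$.

*Step 1: $\tau'=\Phi\circ\tau$ for a local biholomorphism $\Phi$ of $\mathbb H_2$.* This is the classical Lie–Bäcklund argument. Put $\mathcal V=\ker d\tau$ and $\mathcal V'=\ker d\tau'$. By Proposition 3.2,
$$\mathcal D:=\mathcal V\oplus\mathbb C\partial_t=T(-t)\oplus\mathbb C\partial_t=\mathcal V'\oplus\mathbb C\partial_t .$$
The Lie bracket induces a skew form $\mathcal D\times\mathcal D\to TX/\mathcal D\cong\mathcal N$. The subbundles $\mathcal V$ and $\mathcal V'$ are integrable, hence isotropic. The map
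$$\psi:\mathcal V\to\mathcal N,\qquad\psi(v)=[v,\partial_t]=v(\partial_t\tau)\bmod\partial_t\tau,$$
has rank two because $j$ is a submersion.

Suppose that $\mathcal V'\ne\mathcal V$ at some point. Then $\mathcal V'$ contains a vector $\partial_t+v_0$ with $v_0\in\mathcal V$. Isotropy forces $\psi$ to vanish on the hyperplane $\mathcal V\cap\mathcal V'$ of $\mathcal V$, contradicting its rank. So the submersions $\tau$ and $\tau'$ have the same fibres locally, and $\Phi$ exists.

*Step 2: $\Phi$ is induced by some $g\in\mathrm{Sp}_4(\mathbb C)$.* We have $j'=\Phi_*\circ j$. The preimage of the null directions under either $j$ or $j'$ is the divisor $\{t=t_1(m)\}$. Since $j$ is open, $\Phi_*$ sends a nonempty open subset of the bundle of null conics to null directions. The conics are irreducible, so $\Phi$ preserves the conformal structure $\det d\tau$.

This is the standard conformal structure of the Lagrangian Grassmannian of $\mathbb C^4$, which is a quadric threefold. By the holomorphic Liouville theorem, a local conformal biholomorphism of a smooth quadric of dimension at least three extends to an automorphism (see [KO]). Here the automorphism group is $\mathrm{Sp}_4(\mathbb C)/\pm1$.

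*Step 3: $g$ is integral.* Remove from $M\times\mathbb P^1$ the points over which either family has a singular fibre. By analytic continuation, $\tau'=g\tau$ on the universal cover of the complement. Let $\rho,\rho'$ be the monodromy representations in $\mathrm{Sp}_4(\mathbb Z)$. Since $\tau$ has open image,
$$\rho'(\gamma)=\pm\, g\rho(\gamma)g^{-1}\quad\text{for every loop }\gamma .$$

Let $\gamma$ be a meridian around a removed point of $\{m_0\}\times\mathbb P^1$. Then $\rho(\gamma)$ and $\rho'(\gamma)$ are the Picard–Lefschetz transvections in vectors $\delta,\delta'\in\mathbb Z^4$. Here the vector is zero if the fibre is smooth or reducible. Both transformations are unipotent, so the sign is $+$. Hence
$$\langle x,\delta'\rangle\,\delta'=\langle x,g\delta\rangle\, g\delta\quad\text{for all }x,$$
and so $g\delta=\pm\delta'$. By Lemma 6.1 the vectors $\delta$ span $\mathbb Z^4$. Thus $g\in\mathrm{Sp}_4(\mathbb Z)$.

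The meridians generate the fundamental group of the punctured line $\{m_0\}\times\mathbb P^1$. So $g$ is an isomorphism between the two families of principally polarized Jacobians over this punctured line. In genus two, every isomorphism of polarized Jacobians comes from a unique isomorphism of curves. We obtain a holomorphic section of the Isom scheme of the two families of curves. This scheme is finite over the base, so the section is algebraic. The two pencils therefore have isomorphic generic fibres, and their relatively minimal models $S_{m_0}$ and $S'_{m_0}$ are isomorphic. ∎

## 7. Proofs of Theorems A and B

### 7.1. Existence of the pencil

With $k=K^2-2p_g+4\ge0$, the inequality $5K^2\le11p_g-23$ reads $p_g\ge5k+3$.

**Lemma 7.1.** *If $p_g\ge5k+3$, the general member of each component of $\mathfrak M(K^2,p_g)$ has a pencil of type II, with two exceptions. These are the components of double planes branched along an octic ($K^2=2$) and along a curve of degree ten ($K^2=8$).*

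*Proof.* If $p_g\le7$, then $k=0$, and we use Horikawa's classification ([Ho, I]; see also [RR]). The moduli space is irreducible unless $K^2=8$, when it has two components. Apart from the double planes, the general members are double covers of $\mathbb F_0$ or $\mathbb F_1$, with $(a,b)=(3,3),(4,3),(4,4),(5,4)$.

Let $p_g\ge8$. Then $K^2<3p_g-7$ and $K^2<\frac83(p_g-3)$. The existence of a genus two pencil in this range goes back to Horikawa and Xiao; we recall an argument. By the first inequality and Beauville's theorem [Be, §5], the canonical map has degree two onto a surface $Y\subset\mathbb P^{p_g-1}$. By Reid [Re], a nondegenerate surface in $\mathbb P^n$ of degree less than $\frac43(n-2)$ is ruled by lines, unless it is the cubic Veronese surface in $\mathbb P^9$. The exception does not occur, since $K^2\le17$ when $p_g=10$. So $Y$ has a pencil of lines, which is rational because $q=0$.

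Pass to a blow-up of $S$ on which the canonical map and the pencil are morphisms. Let $K$ be the pullback of $K_S$, let $\Gamma$ be its moving part, and let $C$ be a general fibre. Then $\Gamma C=2$ and $\Gamma^2\ge2(p_g-2)$. The curve $C$ is irreducible, since $S$ is not covered by rational curves.

The sections of $\Gamma$ generate a subsheaf $\mathcal O(\alpha)\oplus\mathcal O(\alpha')$ of its direct image, with $\alpha\ge\alpha'\ge0$ and $\alpha+\alpha'=p_g-2$. So $\Gamma-\alpha C$ is effective and $\Gamma-\alpha' C$ is nef. This gives
$$K^2\ge K\Gamma\ge\alpha\,KC,\qquad K^2\ge K\Gamma\ge\alpha' KC+\Gamma(\Gamma-\alpha' C)\ge\alpha' KC+2\alpha .$$
If $KC\ge4$, the first inequality plus twice the second gives $3K^2\ge8(p_g-2)$, which is false. So $KC\le3$. Since $K^2\ge12$, the index theorem shows that the pencil has no base point on $S$. By parity $KC=2$, so it has genus two.

Finally, (1) gives $4b\ge p_g+2-k\ge4k+5$, so $b\ge k+2$. If $k=0$ it gives $4b\ge10$, so $b\ge3$. ∎

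### 7.2. The double planes

For these, the analogue of Theorem 6.2 is Donagi's argument [Do]; compare [Sa]. Let $R$ be the Jacobian ring of a smooth branch curve of degree $d=8$ or $10$, and put $r=d/2-3$. The derivative of the period map is the multiplication $R_d\otimes R_r\to R_{d+r}$. By Macaulay duality, the period map is an immersion.

The symmetrizer lemma [DG] recovers $R_{j-r}\otimes R_r\to R_j$ from $R_j\otimes R_r\to R_{j+r}$ whenever $3(d-2)-j\ge d-1$ and $3(d-2)>j+r$. These inequalities hold for all $j\le d$. Descending from $j=d$, we recover the subring generated by $R_r$, up to degree $d$.

This determines the plane: it is $\mathbb P(R_1^*)$ if $r=1$, and the Veronese surface cut out by $\ker(\mathrm{Sym}^2R_2\to R_4)$ if $r=2$. It also determines the degree $d$ part of the Jacobian ideal, and hence the branch curve up to projective equivalence [Do]. Below, the Kuranishi families of these smooth double planes also count as good families.

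### 7.3. From local to global

This reduction is standard; compare [Vo, §1.1]. Let $\mathfrak X$ be the component containing $S$ in Theorem B, and also in Theorem A when $K^2=8$. Otherwise let $\mathfrak X=\mathfrak M(K^2,p_g)$. Then $S'\in\mathfrak X$, because the Hodge numbers of $H^2$ determine $p_g$ and $K^2$ when $q=0$. For I-surfaces, blowing up the base point only adds a constant summand $\mathbb Q(-1)$ to $H^2$.

The surfaces belonging to good families form a constructible subset of $\mathfrak X$, because the fibres of the pencils have bounded canonical degree. This subset is dense, by Proposition 2.3 and Lemma 7.1. The period maps of good families are immersions. So all components of $\mathfrak X$ have the same dimension $N$, that of the good families, which for pencils is $7e-2k$.

Stratify the remaining locus and use simultaneous resolution. This covers $\mathfrak X$ by countably many marked families over polydiscs, each of which is good or has dimension less than $N$. We may assume that the period map of each good family is an embedding.

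Take a good family $M$ and an arbitrary family $M'$ in this cover, with period maps $\wp,\wp'$. For each of the countably many isomorphisms $\varphi$ between their rational cohomology groups $H^2$, consider the analytic set
$$Z=\{(m,m')\in M\times M':\ \varphi\,\wp(m)=\wp'(m')\}.$$
Discard from $\mathfrak X$ the surfaces lying in no good family of the cover. Discard also the images, under the first projection, of all components of dimension less than $N$ of all the sets $Z$. The discarded set has measure zero.

Suppose that $S$ has not been discarded and that $H^2(S,\mathbb Q)\cong H^2(S',\mathbb Q)$. The pair gives a point $(m,m')$ on a component of dimension at least $N$ of some $Z$. Since $Z\to M'$ is injective, $M'$ has dimension $N$ and is good. The $N$-dimensional submanifolds $\varphi\,\wp(M)$ and $\wp'(M')$ then coincide near $\wp'(m')$. So $\wp'^{-1}\varphi\,\wp$ identifies neighbourhoods of $m$ and $m'$, and makes the two families Hodge equivalent. By Theorem 6.2 or §7.2, $S\cong S'$.

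Finally, by the algebraicity of Hodge loci [CDK], the surfaces $S$ for which the conclusion fails form a countable union of constructible sets. This union has measure zero, so in each component it lies in a countable union of proper closed subvarieties. This proves Theorems A and B. ∎
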